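# ON FREE PRO-$p$ EXTENSIONS OF NUMBER FIELDS UNRAMIFIED OUTSIDE $p$

Claude

*Autonomous unpublished manuscript*

Abstract. In this article, we prove that for every prime $p$, regular or not, the Galois group of $\mathbb{Q}$ unramified outside $p$ has an open subgroup mapping onto a non-abelian free pro-$p$ group. The same holds for the pro-$p$ Galois group unramified outside $p$ of every imaginary abelian field and, if Iwasawa's $\mu$-invariant vanishes, of every number field with a complex place. These results follow from a theorem in group theory: if a finitely generated pro-$p$ group is an extension of $\mathbb{Z}_p$ by a free pro-$p$ group of infinite rank, then it has an open subgroup with a non-abelian free pro-$p$ quotient. We first remove the relations that cup products do not detect, and then solve the others by successive approximation. As a further application, the pro-$p$ analogue of the theorem of Baumslag and Pride holds for almost all presentations.

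Contents

1. Introduction
2. Preliminary
3. The Generic Quotient
4. The Construction of Free Quotients
5. Galois Groups with Restricted Ramification

## 1. Introduction

Igor Shafarevich [12] proved that, for an odd regular prime $p$, the maximal pro-$p$ extension of $\mathbb{Q}(\mu_p)$ unramified outside $p$ has a free pro-$p$ Galois group, of rank $(p+1)/2$. More generally, let $G_S(K)$ be the Galois group of the maximal extension of a number field $K$ unramified outside $S$, and let $G_S(K)(p)$ be its maximal pro-$p$ quotient. In this introduction, $S$ is the set of places above $p$ and $\infty$. The fields for which $G_S(K)(p)$ is free are the $p$-rational fields of Movahhedi and Nguyen Quang Do [9], if $p$ is odd. They are a basic source of Galois extensions with little ramification, for instance of Greenberg's representations with open image [3].

Yamagishi [16] began the study of the largest rank $\rho(K)$ of a free quotient of $G_S(K)(p)$ for other fields. He computed it for some fields whose Galois group is built from local ones, and showed that it can be smaller than $r_2(K)+1$. Lannuzel and Nguyen Quang Do [7] and McCallum [8] related upper bounds for $\rho(K)$ to Greenberg's pseudo-nullity conjecture. Lower bounds are harder to come by, because the relations of $G_S(K)(p)$ are not known explicitly.

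Let us call a profinite group *large* if it has an open subgroup mapping onto a non-abelian free pro-$p$ group. The works above leave open the following existence problems.

a) *Is $G_S(\mathbb{Q})$ large for every prime $p$?*

b) *Is $G_S(K)(p)$ large whenever $K$ has a complex place?*

The answer to (b) is yes if $K$ contains a $p$-rational field with a complex place. This settles (a) when $p$ is regular, and also when $p\equiv 3 \bmod 4$, by using $\mathbb{Q}(\sqrt{-p})$. To our knowledge, (a) was not known for all $p$, and (b) was not known even for all imaginary quadratic fields.

Discrete groups suggest a positive answer. For odd $p$, the group $G_S(K)(p)$ has $r_2(K)+1$ more generators than relations, and Baumslag and Pride [1] showed that a discrete group with at least two more generators than relations has a subgroup of finite index with a non-abelian free quotient. Howie [4] gave a related criterion in terms of the homology of an infinite cyclic cover. Both proofs use that a relator is a word of finite length, so that its lift to a cyclic cover involves a bounded number of generators. This fails for pro-$p$ relators.

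Our main result is the following replacement (Theorem 4.1).

**Theorem A.** *Let $G$ be a finitely generated pro-$p$ group with a closed normal subgroup $N$ such that $G/N\cong\mathbb{Z}_p$. If $N$ is free pro-$p$ and not finitely generated, then $G$ is large.*

In section 5, we combine it with the theorem of Ferrero and Washington [2] to get the following.

**Theorem B.** *Let $p$ be any prime and $K$ a number field.*

a) *The group $G_S(K)$ is large. In particular, $G_S(\mathbb{Q})$ is large.*

b) *The group $G_S(K)(p)$ is large if $K$ contains an imaginary abelian field.*

c) *The group $G_S(K)(p)$ is large if $K$ has a complex place and the cyclotomic $\mu$-invariant of $K(\mu_p)$ vanishes.*

Thus problem (a) is settled completely. Problem (b) is settled for all fields containing an imaginary abelian field, and for the remaining fields we prove it only under Iwasawa's conjecture $\mu=0$. It follows that, for every $p$, every finitely generated pro-$p$ group is of the form $\mathrm{Gal}(M/L)$ with $L$ a number field and $M$ unramified over $\mathbb{Q}$ outside $p$ and $\infty$.

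The proof of Theorem A has two parts. The relations of an open subgroup containing $N$ are dual to a space $H^2$ whose dimension stays bounded as the index grows, while the number of generators tends to infinity. In section 4.1, we show that a homomorphism onto a virtually free group can be built step by step, provided that $H^2$ is generated by cup products in a strong sense. Approximation of this kind goes back to the classification of Demushkin groups [6].

The difficulty is that some relations may be invisible to the cup products that we need, in every open subgroup. We deal with this in section 3. There we construct a quotient of $N$ which is still free of infinite rank, and for which $H^2$ is generated by cup products with twisted coefficients. In section 4.2, we remove the twist by passing to an open subgroup.

In section 4.3, we deduce that almost every pro-$p$ presentation with at least two more generators than relations defines a large group. We do not know whether there are exceptions.

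**Question.** *Is every pro-$p$ group with $d$ generators and at most $d-2$ relations large?*

A positive answer would remove the hypothesis on $\mu$ from Theorem B(c).

## 2. Preliminary

**Notation.** The following conventions hold throughout.

- $p$ is a prime, and $p=2$ is allowed. Subgroups are closed, and homomorphisms and cochains are continuous.
- $[x,y]=xyx^{-1}y^{-1}$.
- A *free-by-cyclic pair* $(G,N)$ consists of a finitely generated pro-$p$ group $G$ and a normal subgroup $N$ which is free pro-$p$, such that $G/N\cong \mathbb{Z}_p$.
- For such a pair, $\gamma\in G$ is a fixed lift of a generator of $G/N$. We put $\gamma_n=\gamma^{p^n}$ and $G_n=N\rtimes\langle\gamma_n\rangle$.
- A *module* is a finite-dimensional $\mathbb{F}_p$-vector space with a continuous action of $N$. All its composition factors are trivial.
- $\mathrm{Hom}$ and $\otimes$ of modules are taken over $\mathbb{F}_p$, and $V^*=\mathrm{Hom}(V,\mathbb{F}_p)$.

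We use the standard facts on the cohomology of profinite groups found in [10] and [11]. In sections 2 and 3, we fix a free-by-cyclic pair $(G,N)$.

2.1. **The Cohomology of the Kernel.** Let $P$ be a module. The action of $N$ factors through $N/N'$ for an open subgroup $N'$ of $N$ which is normal in $G$. For large $n$, the element $\gamma_n$ centralizes $N/N'$. We then make $P$ a $G_n$-module by letting $\gamma_n$ act trivially. Every map of modules is $G_n$-equivariant for large $n$. Whenever finitely many modules are under discussion, $n$ is assumed to be this large.

We write
$$H^1(P):=H^1(N,P)=\varinjlim_n H^1(G_n,P).$$
Since $N$ is free, this functor is right exact.

**Lemma 2.1.** a) *For large $n$, the subspace*
$$D(P):=(\gamma_n-1)H^1(P)$$
*is independent of $n$, and $R(P):=H^1(P)/D(P)$ is finite. The operator $\gamma_n-1$ is surjective on $D(P)$.*

b) *The functor $D$ takes surjections to surjections.*

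c) *$D(\mathbb{F}_p)\neq0$ if and only if $N$ is not finitely generated.*

*Proof.* The restriction $H^1(G_n,P)\to H^1(P)^{\gamma_n}$ is surjective, because $\mathbb{Z}_p$ has cohomological dimension one. Its source is finite, because $G_n$ is finitely generated. Hence the dual of $H^1(P)$ is finitely generated over the discrete valuation ring $\mathbb{F}_p[[\gamma_n-1]]$. So $H^1(P)$ is the direct sum of a divisible module and a finite one. As $\gamma_{n+1}-1=(\gamma_n-1)^p$, we get (a), with $D(P)$ the divisible part. Part (b) follows from the formula in (a) and the right exactness of $H^1$. Finally, $N$ is finitely generated exactly when $H^1(\mathbb{F}_p)$ is finite, which gives (c). $\square$

The Hochschild–Serre spectral sequence gives $H^i(G_n,P)=0$ for $i\geq3$, and a natural isomorphism
$$H^2(G_n,P)\cong H^1(\langle\gamma_n\rangle,H^1(P))\cong H^1(P)/(\gamma_n-1)H^1(P). \tag{1}$$
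Under (1), corestriction from $G_{n+1}$ to $G_n$ is the natural projection. Let $\alpha_n\in H^1(G_n,\mathbb{F}_p)$ be the character that is trivial on $N$ and sends $\gamma_n$ to $1$. For $\delta\in H^1(G_n,\mathbb{F}_p)$, the multiplicativity of the spectral sequence shows that
$$\alpha_n\smile\delta\ \text{ corresponds under (1) to the class of }\pm\,\delta|_N. \tag{2}$$

2.2. **The Iwasawa Cohomology.** Put
$$H^i_{\mathrm{Iw}}(P):=\varprojlim_n H^i(G_n,P),$$
where the transition maps are corestrictions. All the groups in the limit are finite, so a short exact sequence of modules gives a long exact sequence. By (1), we have a natural identification
$$H^2_{\mathrm{Iw}}(P)=R(P),$$
and the projection to $H^2(G_n,P)$ is an isomorphism for large $n$. In particular, $R$ is right exact.

By the projection formula, the cup products on the groups $G_n$ define a bilinear pairing
$$H^1(\mathrm{Hom}(V,P))\times H^1_{\mathrm{Iw}}(V)\xrightarrow{\ \smile\ } R(P),$$
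natural in $V$ and $P$. For Galois groups, pairings of this type are studied by Sharifi [13]. If $a$ is the class of an extension $0\to P\to W\to V\to0$, then $a\smile-$ is the connecting map, for a suitable sign convention. Hence
$$a\smile H^1_{\mathrm{Iw}}(V)=\ker\big(R(P)\to R(W)\big). \tag{3}$$

**Lemma 2.2.** *Let $t=\gamma_n$, where $n$ is so large that $V$ and $P$ are $G_n$-modules and $t$ acts trivially on $R(P)$. Then*
$$(t^{-1}a-a)\smile b=a\smile(tb-b)$$
*for all $a\in H^1(\mathrm{Hom}(V,P))$ and $b\in H^1_{\mathrm{Iw}}(V)$.*

*Proof.* Cup products commute with conjugation. So $t^{-1}a\smile b=t^{-1}(a\smile tb)=a\smile tb$. $\square$

## 3. The Generic Quotient

3.1. **The Definition.** We single out the modules that can be built from divisible cohomology classes.

**Definition 3.1.** *An extension of modules $0\to P\to W\to V\to0$ is* **generic** *if its class lies in $D(\mathrm{Hom}(V,P))$. We denote by $\mathcal{V}$ the smallest class of modules that contains $\mathbb{F}_p$, is closed under isomorphisms, submodules and quotients, and contains $W$ whenever $W$ is a generic extension of two of its members.*

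Since $D$ is an additive functor, pushouts, pullbacks and direct sums of generic extensions are generic. So is the tensor product of a generic extension with any module. Split extensions are generic, so $\mathcal{V}$ is closed under direct sums.

Let $N_0$ be the set of elements of $N$ that act trivially on all members of $\mathcal{V}$. Conjugation by $\gamma$ commutes with every $\gamma_n$, so it preserves generic extensions and the class $\mathcal{V}$. Therefore $N_0$ is normal in $G$. We put
$$\overline{N}=N/N_0,\qquad \overline{G}=G/N_0,$$
and call $\overline{G}$ *the generic quotient* of $G$.

**Lemma 3.1.** *A module belongs to $\mathcal{V}$ if and only if $N_0$ acts trivially on it.*

*Proof.* Fix $B\in\mathcal{V}$. The class of modules $P$ with $P\otimes B\in\mathcal{V}$ contains $\mathbb{F}_p$ and is closed under the operations of Definition 3.1. So $\mathcal{V}$ is closed under tensor products.

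Suppose that $N_0$ acts trivially on $P$. By compactness, there is a $V\in\mathcal{V}$ such that the action on $P$ factors through the image $Q$ of $N$ in $\mathrm{GL}(V)$. Every function $Q\to\mathbb{F}_p$ is a polynomial in the matrix coefficients of $V$. Thus $\mathrm{Map}(Q,\mathbb{F}_p)$ is a quotient of a direct sum of tensor powers of $V$, and lies in $\mathcal{V}$. The module $P$ embeds in a direct sum of copies of it, so $P\in\mathcal{V}$. The converse holds by definition. $\square$

For $P\in\mathcal{V}$, inflation identifies $H^1(\overline{N},P)$ with the set of classes in $H^1(P)$ that vanish on $N_0$. These are the classes of the extensions $0\to P\to W\to\mathbb{F}_p\to0$ with $W\in\mathcal{V}$. In particular,
$$D(P)\subset H^1(\overline{N},P)\subset H^1(P). \tag{4}$$

**Definition 3.2.** *For a module $P$, let $C(P)\subset R(P)$ be the set of all products*
$$a\smile b,\qquad V\in\mathcal{V},\quad a\in D(\mathrm{Hom}(V,P)),\quad b\in H^1_{\mathrm{Iw}}(V).$$
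*We put $E(P)=R(P)/C(P)$.*

Taking direct sums of the modules $V$ shows that $C(P)$ is a subspace. It is functorial in $P$. By Lemma 2.1(b), applied to $\mathrm{Hom}(V,-)$, the functor $C$ takes surjections to surjections. Since $R$ is right exact, it follows that $E$ is right exact.

3.2. **The Exactness of $E$.** The next statement is the main step of this section.

**Proposition 3.1.** *The functor $E$ is exact on $\mathcal{V}$.*

We first treat generic extensions.

**Lemma 3.2.** *Let $0\to P_1\to P\to P_2\to0$ be a generic extension with $P_1,P_2\in\mathcal{V}$. Then $E(P_1)\to E(P)$ is injective.*

*Proof.* Let $e\in D(\mathrm{Hom}(P_2,P_1))$ be the class of the extension. Suppose that $x\in R(P_1)$ maps to $a\smile b\in C(P)$, with $V$, $a$, $b$ as in Definition 3.2. We must show that $x\in C(P_1)$.

We begin by changing $a$ and $b$. Choose a finite set $\Sigma\subset H^1(\mathrm{Hom}(V,P_1))$ of representatives for $R(\mathrm{Hom}(V,P_1))$. Choose $t=\gamma_n$ that fixes every element of $\Sigma$ and acts trivially on $R(P)$ and $R(P_1)$. By divisibility, $a=t^{-1}a_0-a_0$ for some $a_0\in D(\mathrm{Hom}(V,P))$. Put $b_0=tb-b$. Lemma 2.2 gives
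$$a_0\smile b_0=a\smile b,\qquad \varepsilon\smile b_0=0\quad\text{for all }\varepsilon\in\Sigma. \tag{5}$$

Let $W$ be the extension of $V$ by $P$ with class $a_0$, and put $V'=W/P_1$. We have a commutative diagram with exact rows
$$\begin{array}{ccccccccc}
0&\longrightarrow&P_1&\longrightarrow&W&\longrightarrow&V'&\longrightarrow&0\\
&&\downarrow&&\|&&\downarrow{\scriptstyle q}&&\\
0&\longrightarrow&P&\longrightarrow&W&\longrightarrow&V&\longrightarrow&0.
\end{array}$$
Let $a'\in H^1(\mathrm{Hom}(V',P_1))$ be the class of the top row.

The extension $0\to P_2\to V'\to V\to0$ is a pushout of the bottom row. So it is generic, and $V'\in\mathcal{V}$. Its connecting map sends $b_0$ to the image of $a_0\smile b_0$ in $R(P_2)$. This image is zero, because $a_0\smile b_0$ comes from $x\in R(P_1)$. Hence $b_0=q_*b'$ for some $b'\in H^1_{\mathrm{Iw}}(V')$.

By the diagram, $a'\smile b'$ and $x$ have the same image $a_0\smile b_0$ in $R(P)$. So (3) gives
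$$x-a'\smile b'\in e\smile H^1_{\mathrm{Iw}}(P_2)\subset C(P_1).$$

It remains to show that $a'\smile b'\in C(P_1)$. Consider the exact sequence
$$H^1(\mathrm{Hom}(V,P_1))\xrightarrow{q^*}H^1(\mathrm{Hom}(V',P_1))\to H^1(\mathrm{Hom}(P_2,P_1)).$$
The class $a'$ maps to $e$. By Lemma 2.1(b), $e$ also has a preimage in $D(\mathrm{Hom}(V',P_1))$. Therefore
$$a'=a''+q^*\varepsilon,\qquad a''\in D(\mathrm{Hom}(V',P_1)),\quad\varepsilon\in\Sigma.$$
By (5), we obtain $a'\smile b'=a''\smile b'+\varepsilon\smile b_0=a''\smile b'$, which lies in $C(P_1)$. $\square$

*Proof of Proposition 3.1.* Let $c=\dim E(\mathbb{F}_p)$. For every exact sequence $0\to P_1\to P\to P_2\to0$ of modules, right exactness gives
$$\dim E(P)\leq\dim E(P_1)+\dim E(P_2). \tag{6}$$
By induction, $\dim E(P)\leq c\dim P$ for all $P$.

Consider the members $P$ of $\mathcal{V}$ with $\dim E(P)=c\dim P$. They include $\mathbb{F}_p$. They are closed under submodules and quotients by (6), and under generic extensions by Lemma 3.2. So they make up all of $\mathcal{V}$. Hence (6) is an equality for every exact sequence in $\mathcal{V}$, which means that $E$ is exact. $\square$

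3.3. **The Structure of the Generic Quotient.** We can now compute the middle term of (4).

**Proposition 3.2.** *For $P\in\mathcal{V}$, we have $H^1(\overline{N},P)/D(P)=C(P)$ inside $R(P)$.*

*Proof.* Let $\psi\in H^1(\overline{N},P)$ be the class of an extension $0\to P\to W\to\mathbb{F}_p\to0$ in $\mathcal{V}$. Then $\psi$ maps to zero in $H^1(W)$. The map $E(P)\to E(W)$ is injective by Proposition 3.1. So the image of $\psi$ in $R(P)$ lies in $C(P)$.

Conversely, suppose that $\psi\in H^1(P)$ has image in $C(P)$. By (3), there is an inclusion $P\subset W$ with $W\in\mathcal{V}$ such that $\psi$ maps into $D(W)$. By (4), the composite of $\psi|_{N_0}\colon N_0\to P$ with $P\subset W$ is zero. So $\psi$ vanishes on $N_0$. $\square$

**Theorem 3.1.** *Suppose that $N$ is not finitely generated. Then $(\overline{G},\overline{N})$ is a free-by-cyclic pair, and $\overline{N}$ is not finitely generated. Moreover, this pair has the following property:*

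$(\ast)$ *there are a module $V$ and a class $a\in D(V^*)$ with $a\smile H^1_{\mathrm{Iw}}(V)=R(\mathbb{F}_p)$.*

*Proof.* Both $D$ and $C$ take surjections to surjections. By Proposition 3.2 and Lemma 3.1, so does $H^1(\overline{N},-)$ on finite $\mathbb{F}_p[\overline{N}]$-modules.

Let $y\in H^2(\overline{N},\mathbb{F}_p)$. It maps to zero in $H^2(\overline{N},P)$ for $P=\mathrm{Map}(Q,\mathbb{F}_p)$, where $Q$ is a large enough finite quotient of $\overline{N}$. So $y$ is the boundary of a class in $H^1(\overline{N},P/\mathbb{F}_p)$. That class lifts to $H^1(\overline{N},P)$, so $y=0$. Hence $\overline{N}$ is free.

Write $\overline{D}$ and $\overline{R}$ for the functors of Lemma 2.1 attached to $(\overline{G},\overline{N})$. By (4), $\overline{D}(P)=D(P)$. In particular, $\overline{N}$ is not finitely generated. By Proposition 3.2, $\overline{R}(P)=C(P)\subset R(P)$.

The space $C(\mathbb{F}_p)$ is finite. Taking a direct sum, we find a single generic extension $0\to\mathbb{F}_p\to W\to V\to0$ in $\mathcal{V}$ such that $C(\mathbb{F}_p)$ maps to zero in $R(W)$. Its class $a$ lies in $\overline{D}(V^*)$, and the map $\overline{R}(\mathbb{F}_p)\to\overline{R}(W)$ is zero. Now (3), for the pair $(\overline{G},\overline{N})$, gives $(\ast)$. $\square$

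**Example 3.1.** *Let $G$ be the free pro-$p$ product of $\langle\gamma,x\rangle\cong\mathbb{Z}_p^2$ and $\langle y\rangle\cong\mathbb{Z}_p$, and let $N$ be the normal closure of $x$ and $y$. Every divisible class restricts to zero on $\langle x\rangle$, so the products in Definition 3.2 do not detect the relation $[\gamma,x]=1$. The generic quotient kills $x$, and this relation with it.*

## 4. The Construction of Free Quotients

In this section, $H^i(G)$ stands for $H^i(G,\mathbb{F}_p)$. Let
$$\Pi=\langle u,v\mid v^p=1\rangle$$
be the free pro-$p$ product of $\mathbb{Z}_p$ and $\mathbb{Z}/p$. Its abelianization is $\mathbb{Z}_p\times\mathbb{Z}/p$. The conjugates $v^juv^{-j}$, for $0\leq j<p$, freely generate a free pro-$p$ subgroup of index $p$. So $\Pi$ is large.

4.1. **The Lifting Criterion.** For a pro-$p$ group $G$, let $H^1_0(G)\subset H^1(G)$ be the space of characters that lift to $\mathbb{Z}/p^2$. It is the kernel of the Bockstein map $H^1(G)\to H^2(G)$.

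**Proposition 4.1.** *Let $G$ be a pro-$p$ group with a surjection $(\widetilde\alpha,\beta)\colon G\to\mathbb{Z}_p\times\mathbb{Z}/p$, and put $\alpha=\widetilde\alpha \bmod p$. Suppose that $\alpha\smile\beta=0$ and that the map*
$$H^1_0(G)\to H^2(G)\oplus H^2(G),\qquad\delta\mapsto(\alpha\smile\delta,\ \beta\smile\delta) \tag{7}$$
*is surjective. Then $(\widetilde\alpha,\beta)$ lifts to a surjection $G\to\Pi$.*

*Proof.* Let $\Pi_1=\Pi$ and $\Pi_{i+1}=[\Pi,\Pi_i]$, and write $L_i=\Pi_i/\Pi_{i+1}$ additively. The group $L_2$ is generated by $[v,u]$, and
$$L_{i+1}=[u,L_i]+[v,L_i].$$
Since $v^p=1$, each $L_i$ with $i\geq2$ is a finite-dimensional $\mathbb{F}_p$-vector space.

We construct homomorphisms $\varphi_i\colon G\to\Pi/\Pi_{i+1}$ for $i\geq2$ that lift $(\widetilde\alpha,\beta)$ and satisfy $\varphi_{i+1}\equiv\varphi_i \bmod \Pi_i$. The map $g\mapsto u^{\widetilde\alpha(g)}v^{\beta(g)}$ to $\Pi/\Pi_3$ has factor set $(g,h)\mapsto\beta(g)\alpha(h)[v,u]$. Its class is $(\beta\smile\alpha)\otimes[v,u]=0$. So $\varphi_2$ exists.

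Suppose that $\varphi_i$ is given. Choose a continuous map $s\colon G\to\Pi/\Pi_{i+2}$ lifting it. The obstruction to lifting $\varphi_i$ to a homomorphism is the class
$$o(\varphi_i)\in H^2(G)\otimes L_{i+1}$$
of $(g,h)\mapsto s(g)s(h)s(gh)^{-1}$.

The group $\Pi_i/\Pi_{i+2}$ is abelian, as $i\geq2$, and it is killed by $p^2$. Take $w\in\Pi_i/\Pi_{i+2}$, and take $\delta\in H^1_0(G)$ with a lift $\widetilde\delta\colon G\to\mathbb{Z}/p^2$. Put
$$s'(g)=w^{\widetilde\delta(g)}s(g).$$
Modulo $\Pi_{i+1}$ the element $w$ is central. So $s'$ induces a homomorphism $\varphi_i'\colon G\to\Pi/\Pi_{i+1}$, congruent to $\varphi_i$ modulo $\Pi_i$. We compute
$$s'(g)s'(h)s'(gh)^{-1}=[s(g),w]^{\delta(h)}\cdot s(g)s(h)s(gh)^{-1}.$$
In $L_{i+1}$, we have $[s(g),w]=\alpha(g)[u,w]+\beta(g)[v,w]$. Therefore
$$o(\varphi_i')=o(\varphi_i)+(\alpha\smile\delta)\otimes[u,w]+(\beta\smile\delta)\otimes[v,w].$$
By the surjectivity of (7), these correction terms generate $H^2(G)\otimes L_{i+1}$. After finitely many such changes the obstruction vanishes, and we let $\varphi_{i+1}$ be a lift.

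The maps $\varphi_i \bmod \Pi_i$ are compatible, so they define a homomorphism $G\to\Pi$ lifting $(\widetilde\alpha,\beta)$. It is surjective because it is surjective onto the abelianization of the pro-$p$ group $\Pi$. $\square$

4.2. **Verification of the Criterion.** We prove Theorem A in the following form.

**Theorem 4.1.** *Let $(G,N)$ be a free-by-cyclic pair such that $N$ is not finitely generated. Then there is a surjection from an open subgroup of $G$ onto a free pro-$p$ group of rank $p$, whose kernel is contained in $N$.*

The first step is to replace the module $V$ of property $(\ast)$ by a trivial one.

**Lemma 4.1.** *Suppose that $(G,N)$ has property $(\ast)$. Let $N'$ be an open subgroup of $N$ that is normal in $G$ and acts trivially on $V$, and put $G'=N'\rtimes\langle\gamma\rangle$. Then, for the free-by-cyclic pair $(G',N')$, the space $R(\mathbb{F}_p)$ is spanned by the products $a'\smile b'$ with $a'\in D(\mathbb{F}_p)$ and $b'\in H^1_{\mathrm{Iw}}(\mathbb{F}_p)$.*

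*Proof.* We mark the objects attached to $(G',N')$ with a prime. Let $Q=N/N'$, and let $X\subset R'(\mathbb{F}_p)$ be the span in question.

For large $n$, we have $G_n/N'=Q\times\langle\gamma_n\rangle$. So $G'_n$ is normal in $G_n$ with quotient $Q$. The action of $Q$ on cohomology commutes with $\gamma_n$, with the transition maps and with cup products. Hence $X$ is a $Q$-submodule. Since $H^2(G_n,-)$ is right exact, Shapiro's lemma shows that corestriction induces an isomorphism
$$R'(\mathbb{F}_p)_Q\xrightarrow{\ \sim\ }R(\mathbb{F}_p).$$
As $Q$ is a $p$-group, Nakayama's lemma reduces us to proving that $\mathrm{cor}(X)=R(\mathbb{F}_p)$.

The corestriction $H^1(N',V^*)\to H^1(N,V^*)$ is surjective, because $N$ is free. It commutes with $\gamma_n$ for large $n$, so it maps $D'(V^*)$ onto $D(V^*)$. Write the class $a$ of $(\ast)$ as $\mathrm{cor}(a_1)$ with $a_1\in D'(V^*)$.

Since $G_n=G'_nG_{n+1}$ and $G'_n\cap G_{n+1}=G'_{n+1}$, restriction from $G_n$ to $G'_n$ commutes with corestriction along the two towers. It therefore acts on Iwasawa cohomology. For $b\in H^1_{\mathrm{Iw}}(V)$, the projection formula gives
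$$a\smile b=\mathrm{cor}(a_1\smile\mathrm{res}\,b).$$
The module $V$ is trivial for $N'$, so $a_1\smile\mathrm{res}\,b\in X$. By $(\ast)$, the lemma follows. $\square$

*Proof of Theorem 4.1.* It is enough to prove the theorem for $(\overline{G},\overline{N})$, or for the pair given by an open subgroup of $\overline G$. By Theorem 3.1 and Lemma 4.1, we may thus assume that $R:=R(\mathbb{F}_p)$ is spanned by the products of $D:=D(\mathbb{F}_p)$ with $H^1_{\mathrm{Iw}}(\mathbb{F}_p)$. We still have $D\neq0$, since an open subgroup of a group that is not finitely generated is not finitely generated.

*The choice of $\beta$.* Fix $t=\gamma_m$ acting trivially on $R$, and put
$$B=(t-1)H^1_{\mathrm{Iw}}(\mathbb{F}_p).$$
By Lemma 2.2 and the divisibility of $D$, the products of $D$ with $B$ still span $R$. For a non-zero linear form $\lambda$ on $R$, the subspace
$$D_\lambda=\{a\in D\mid\lambda(a\smile B)=0\}$$
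is therefore proper. It is stable under $t$. On $D/D_\lambda$, the operator $t-1$ is surjective and locally nilpotent, so this non-zero quotient is infinite.

There are fewer than $p^{\dim R}$ forms $\lambda$. Choose a non-zero finite subspace of $D$ in which every $D_\lambda$ cuts out a subspace of codimension at least $\dim R$. By counting, it contains a non-zero $\beta$ that lies in no $D_\lambda$. Then
$$\beta\smile B=R. \tag{8}$$

*The choice of the layer.* Take $n>m$ so large that $(\gamma_{n-1}-1)H^1(\mathbb{F}_p)=D$, and that $\gamma_{n-1}$ fixes $\beta$ and every element of some set of representatives of $R$ in $H^1(\mathbb{F}_p)$. By (1), we have $H^2(G_n)=R$, and corestriction $H^2(G_n)\to H^2(G_{n-1})$ is an isomorphism. Since $\mathrm{cor}\circ\mathrm{res}=p$, the restriction $H^2(G_{n-1})\to H^2(G_n)$ is zero.

Extend $\beta$ to a character of $G_n$. Let $\widetilde\alpha\colon G_n\to\mathbb{Z}_p$ be the map that is trivial on $N$ and sends $\gamma_n$ to $1$. Then $(\widetilde\alpha,\beta)$ is surjective, because $\beta|_N\neq0$. By (2), $\alpha\smile\beta=0$, because $\beta|_N\in D$.

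*The surjectivity of (7) for $G_n$.* We use two kinds of characters.

First, let $b=(b_j)_j\in B$ and put $\delta=b_n$. The Bockstein map commutes with $t$, and $t$ acts trivially on $H^2(G_n)$. As $\delta\in(t-1)H^1(G_n)$, we get $\delta\in H^1_0(G_n)$. For every $j\geq n$, we have
$$\delta|_N=\mathrm{cor}(b_j)|_N=(\gamma_n-1)^{p^{j-n}-1}\,(b_j|_N).$$
Hence $\delta|_N\in D$, and $\alpha\smile\delta=0$ by (2). By (8), the product $\beta\smile\delta$ takes every value in $H^2(G_n)$. So the image of (7) contains $0\oplus H^2(G_n)$.

Second, let $\delta$ be the restriction of a character of $G_{n-1}$. Its Bockstein is restricted from $H^2(G_{n-1})$, so $\delta\in H^1_0(G_n)$. Each of the chosen representatives of $R$ extends to $G_{n-1}$. By (2), the product $\alpha\smile\delta$ therefore takes every value in $H^2(G_n)$.

Thus (7) is surjective, and Proposition 4.1 gives a surjection $G_n\to\Pi$. Its kernel lies in $\ker\widetilde\alpha=N$. We conclude by taking the preimage of the free subgroup of index $p$ in $\Pi$. $\square$

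4.3. **Presentations with Few Relations.** Let $F$ be a free pro-$p$ group of finite rank $d$, and let $w_1,\dots,w_r\in F$ with $r\leq d-2$. Let $\mathcal{R}$ be their normal closure and put $G=F/\mathcal{R}$. Since $r<d$, there is a surjection $\pi\colon F\to\mathbb{Z}_p$ that kills all the $w_i$. Put $\mathcal{N}=\ker\pi$. The module
$$A=\mathcal{N}/\mathcal{N}^p[\mathcal{N},\mathcal{N}]$$
is free of rank $d-1$ over $\mathbb{F}_p[[F/\mathcal{N}]]\cong\mathbb{F}_p[[T]]$.

**Corollary 4.1.** a) *If the images of $w_1,\dots,w_r$ in $A$ are linearly independent over $\mathbb{F}_p[[T]]$, then $G$ is large.*

b) *Fix any $r\leq d-2$ cosets of $[F,F]$ in $F$. For Haar-almost every choice of $w_1,\dots,w_r$ in these cosets, $G$ is large.*

*Proof.* a) Put $N=\mathcal{N}/\mathcal{R}$. As $\mathcal{N}$ is free, we have an exact sequence
$$0\to H_2(N,\mathbb{F}_p)\to\mathcal{R}/\mathcal{R}^p[\mathcal{R},\mathcal{N}]\to A\to H_1(N,\mathbb{F}_p)\to0.$$
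The second term is generated over $\mathbb{F}_p[[T]]$ by the $w_i$, so the middle map is injective. Hence $N$ is free. Moreover, $H_1(N,\mathbb{F}_p)$ has rank $d-1-r\geq1$, so $N$ is not finitely generated. Theorem 4.1 applies.

b) The map $\pi$ can be chosen to depend only on the cosets. The image of $[F,F]$ in $A$ is $TA$. So the images of the $w_i$ are independent random vectors, uniformly distributed in cosets of $TA$. A submodule of $A$ of rank less than $d-1$ has measure zero. Hence the condition of (a) holds almost surely. $\square$

## 5. Galois Groups with Restricted Ramification

In this section, $K$ is a number field and $S$ is a finite set of places containing those above $p$ and $\infty$. We write $K_S(p)$ for the maximal pro-$p$ extension of $K$ unramified outside $S$, and $K_\infty=\bigcup K_n$ for the cyclotomic $\mathbb{Z}_p$-extension.

5.1. **The Galois Group over the Cyclotomic Tower.** The $\mu$-invariant of $K_\infty/K$ vanishes if and only if the $p$-ranks of the class groups of the $K_n$ are bounded ([15] Prop. 13.23).

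**Theorem 5.1** ([2])**.** *The cyclotomic $\mu$-invariant of an abelian extension of $\mathbb{Q}$ vanishes.*

The next statement is well known (cf. [5] and [10] Ch. XI, §3). We include its proof.

**Proposition 5.1.** *Suppose that $p$ is odd or $\sqrt{-1}\in K$, and that the cyclotomic $\mu$-invariant of $K(\mu_p)$ vanishes. Put $G=G_S(K)(p)$ and $N=\mathrm{Gal}(K_S(p)/K_\infty)$. Then $(G,N)$ is a free-by-cyclic pair. If $K$ has a complex place, then $N$ is not finitely generated.*

*Proof.* The group $G$ is finitely generated by class field theory. Put $K'=K(\mu_p)$. Kummer theory gives exact sequences
$$0\to \mathrm{Cl}_S(K'_n)/p\to H^2(G_S(K'_n),\mu_p)\to\bigoplus_{v\in S(K'_n)}\mathrm{Br}(K'_{n,v})[p],$$
compatible with restriction ([10] Ch. VIII, §3).

The field $K'$ has no real place, and the local degrees of $K'_\infty/K'$ at finite places are divisible by $p^\infty$. So the direct limit of the right-hand terms is zero.

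The left-hand terms have bounded order, and the norm maps between them are surjective for large $n$. The norm maps are therefore eventually bijective. Extension of ideals from $K'_n$ to $K'_{n+1}$, followed by the norm, is multiplication by $p$. So the extension maps are eventually zero.

It follows that $H^2(G_S(K'_\infty),\mathbb{F}_p)=0$. As $[K'_\infty:K_\infty]$ is prime to $p$, also $H^2(G_S(K_\infty),\mathbb{F}_p)=0$. The group $N$ is the maximal pro-$p$ quotient of $G_S(K_\infty)$, and inflation from that quotient is injective on $H^2(-,\mathbb{F}_p)$. Hence $N$ is free.

Finally, $K_n$ has at least $r_2(K)p^n+1$ independent $\mathbb{Z}_p$-extensions. So $N$ needs at least $r_2(K)p^n$ generators, for every $n$. $\square$

5.2. **The Free Extensions.** Proposition 5.1 and Theorem 4.1 give the following at once.

**Theorem 5.2.** *Suppose that $K$ has a complex place and satisfies the hypotheses of Proposition 5.1. Then there are fields*
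$$K\subset L\subset M\subset K_S(p)$$
*such that $L/K$ is finite, $M$ contains $K_\infty$, and $M/L$ is Galois with free pro-$p$ Galois group of rank $p$.*

*Proof of Theorem B.* An open subgroup of a non-abelian free pro-$p$ group is again non-abelian and free. Hence a profinite group is large as soon as one of its open subgroups has a homomorphism with open image to a large group. We use this for the natural maps $G_S(K)(p)\to G_S(k)(p)$ and $G_S(K)\to G_S(k)(p)$, where $k\subset K$.

Let $p=2$. By Theorems 5.1 and 5.2, $G_S(\mathbb{Q}(\sqrt{-1}))(2)$ is large. Since $K(\sqrt{-1})\subset K_S(2)$, all three assertions follow, for every $K$.

Let $p$ be odd. Part (c) is Theorem 5.2. If $k$ is an imaginary abelian field, then $k(\mu_p)$ is abelian, so $G_S(k)(p)$ is large by Theorems 5.1 and 5.2. This gives (b). For (a), apply (b) to $K(\mu_p)$, which is unramified over $K$ outside $S$. $\square$

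**Corollary 5.1.** *For every prime $p$, there is a number field $L$, unramified over $\mathbb{Q}$ outside $p$ and $\infty$, whose cyclotomic layers $L_n$ satisfy*
$$\rho(L_n)\geq(p-1)p^n+1\quad\text{for all }n\geq0.$$
*In particular, every finitely generated pro-$p$ group is the Galois group of an extension $M'/L_n$ for some $n$, with $M'$ unramified over $\mathbb{Q}$ outside $p$ and $\infty$.*

*Proof.* Apply Theorem 5.2 to $K=\mathbb{Q}(\mu_{2p})$, with $S$ the set of places above $p$ and $\infty$. The field $M$ contains $L_n$. By the Schreier formula, $\mathrm{Gal}(M/L_n)$ is free of rank $(p-1)p^n+1$. $\square$

**Remark.** (a) *For odd $p$, the complex place in Theorem B(c) is necessary if Leopoldt's conjecture holds. If $K$ is totally real, then so is every finite subextension of $K_S(p)/K$, and the conjecture says that no open subgroup of $G_S(K)(p)$ maps onto $\mathbb{Z}_p^2$. A proof of Leopoldt's conjecture has been announced by OpenAI (see [14] §2.1). None of our results depends on it.*

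(b) *Theorem 5.2 remains true for any other $\mathbb{Z}_p$-extension $K_\infty/K$, if the hypothesis on $\mu$ is replaced by $H^2(G_S(K_\infty),\mathbb{F}_p)=0$. The proof is the same.*

(c) *The argument gives no bound for $[L:K]$, because it does not control the module $V$ in Theorem 3.1.*
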